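# On the smooth classification of rational surfaces by linear elliptic theory

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper gives an elementary proof of the following theorem of Friedman and Qin [7]:

**Theorem 0.1.** *A complex surface of general type and a rational surface are never diffeomorphic.*

The surfaces need not be minimal, and diffeomorphisms need not preserve orientation. Together with the classification of surfaces, the same argument gives their answer to Severi's question, with no separate treatment of elliptic surfaces:

**Corollary 0.2.** *Every complex structure on the smooth manifold underlying a rational surface is rational.*

Donaldson [4] found the first surface which is homeomorphic but not diffeomorphic to a rational surface, and Friedman and Morgan [5] extended his result to all Dolgachev surfaces and their blowups. Pidstrigach and Tyurin [17] treated minimal surfaces of general type, and the general case followed in [7]. These proofs use moduli spaces of instantons and stable bundles.

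Much shorter proofs came with the Seiberg–Witten invariants [19]. They are due to Okonek and Teleman [16], Friedman and Morgan [6], and Brussee [3]. The most direct route is through scalar curvature: rational surfaces carry metrics of positive scalar curvature, and surfaces of general type do not (LeBrun [13] in the minimal case, and [6, Corollary 1.5] in general).

These deductions are short once the invariants have been constructed and computed, but that is where the work lies. It consists of:

- forming the quotient by the gauge group;
- proving compactness by the maximum principle, gauge fixing and bootstrapping;
- infinite-dimensional transversality, or a substitute for it;
- controlling reducible solutions and chambers;
- solving the equations for a Kähler metric, which is done in [6] and [16] with the Kazdan–Warner theorem.

We follow the scalar curvature route, but need none of these five steps. The only differential equations we solve are linear. We use Hodge theory, the Lichnerowicz formula, Rellich's lemma and Sard's theorem in finite dimensions, and we assume no result from gauge theory.

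Here is the idea. A spinor $\varphi$ determines a self-dual $2$-form $\sigma$, quadratic in $\varphi$, with $|\sigma|=\sqrt2|\varphi|^2$. We take a harmonic spinor of $L^2$ norm one, let the connection vary in a *finite-dimensional* space, and impose finitely many conditions relating the connection to $\sigma$. The Lichnerowicz formula then says that $\sigma$ is bounded in the Sobolev space $L^1_1$ and is almost orthogonal to many exact forms. As the space of connections grows, a subsequence of the forms $\sigma$ converges in $L^1$ to a nonzero closed self-dual form. Neither the connections nor the spinors have to converge, and this is why the nonlinear analysis disappears. The limit satisfies a curvature inequality which implies Theorem 0.1.

Section 1 deduces the theorem from this inequality. Section 2 sets up the finite system and passes to the limit. Section 3 solves the system by a count modulo $2$.

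Much of this is adapted from earlier work. The inequality is LeBrun's [14]. He derived it from the Seiberg–Witten invariants, and in studying the case of equality he also obtained a harmonic form as a limit of forms quadratic in spinors. Section 1 is a version of the arguments in [6] and [16]. Our system is a truncation of the Seiberg–Witten equations, with a large parameter as in Taubes [18] and a normalized spinor as in Kronheimer and Mrowka [11]. Lemma 3.1 adapts Witten's calculation on Kähler surfaces ([19]; see [6, Section 2]). Finite-dimensional approximations were introduced by Furuta [8] and Bauer and Furuta [2], and Furuta and Matsuo [9] simplified compactness by modifying the equations. Those three papers still rest on a priori estimates for the full nonlinear system. What appears to be new here is the truncation of the connection alone, combined with compactness for $\sigma$ alone.

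## 1. The curvature inequality and the reduction to it

### 1.1. Generalities on surfaces

Complex surfaces are compact and connected, and carry the complex orientation. Let $X$ be a Kähler surface with Kähler form $\omega$. The space $H^{1,1}_{\mathbb R}$ consists of the classes in $H^2(X;\mathbb R)$ whose product with every holomorphic $2$-form is zero. By the Hodge index theorem, the intersection form on $H^{1,1}_{\mathbb R}$ is nondegenerate with exactly one positive square. Set
$$\mathcal P=\{x\in H^{1,1}_{\mathbb R}: x^2>0,\ x\cdot[\omega]>0\}.$$
Every class of positive square in $H^{1,1}_{\mathbb R}$ lies in $\mathcal P$ or in $-\mathcal P$, and $x\cdot y\ge0$ for all $x,y$ in the closure $\overline{\mathcal P}$.

We use the following classical facts.

**(A)** [1] Blowing up a point preserves the Kähler property, and is smoothly a connected sum with $\overline{\mathbb P}^2$. A rational surface is diffeomorphic to $S^2\times S^2$ or to some $\mathbb P^2\#\ell\overline{\mathbb P}^2$.

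**(B)** [1] A surface of Kodaira dimension $\kappa\geq0$ is an iterated blowup of a minimal surface $X_0$. We have $K_{X_0}^2\ge0$, and some positive multiple of $K_{X_0}$ has a nonzero section. If $\kappa=2$, then $X_0$ is projective.

**(C)** [10, Theorem A] If two closed manifolds of the same dimension, at least $3$, have metrics of positive scalar curvature, then so does their connected sum.

By (A) and (C), every rational surface has $b_1=0$ and a metric of positive scalar curvature. Neither property depends on an orientation.

The next statement will be proved in Sections 2 and 3.

**Theorem 1.1.** *Let $X$ be a Kähler surface with $b_1(X)=0$. Let $g$ be any Riemannian metric on the underlying smooth manifold, with scalar curvature $s$. Then there is a closed $g$-self-dual $2$-form $\sigma$ such that $[\sigma]\in\mathcal P$ and*
$$\int_X s\,|\sigma|_g\,dv_g\le-4\sqrt2\,\pi\,K_X\cdot[\sigma].$$

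The classes of closed $g$-self-dual forms make up a positive definite subspace of $H^2(X;\mathbb R)$. This subspace meets $H^{1,1}_{\mathbb R}$ in at most a line, so $[\sigma]$ is unique up to a positive factor. Hence:

**Corollary 1.2.** *If moreover $s>0$, then $K_X\cdot x<0$ for every $x\in\mathcal P$ which is represented by a closed $g$-self-dual form.* ∎

### 1.2. Proof of Theorem 0.1

We first recall a well-known construction.

**Lemma 1.3.** *Let $X$ be the blowup of a surface at distinct points, with exceptional curves $E_1,\dots,E_\ell$. For each $i$ there is an orientation-preserving diffeomorphism $\psi_i$ of $X$ such that $\psi_i^*x=x+2(x\cdot E_i)E_i$ for all $x\in H^2(X;\mathbb R)$.*

*Proof.* Take coordinates $z=(z_1,z_2)$ on a small ball centered at the $i$th point. Let $R_\chi$ fix the real parts of $z_1,z_2$ and rotate the plane of their imaginary parts through the angle $\chi$. Choose a smooth function $\chi(|z|)$ equal to $\pi$ near the center and to $0$ near the boundary.

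The diffeomorphism $z\mapsto R_{\chi(|z|)}z$ extends by the identity outside the ball. It is complex conjugation near the center, so it lifts to $X$. The lift reverses the orientation of $E_i$ and fixes the cycles outside the ball, which span $E_i^\perp$. ∎

**Proposition 1.4.** *Let $X_0$ be a minimal Kähler surface with $b_1=0$ and $\kappa\ge0$. Then $X_0\#\ell\overline{\mathbb P}^2$ has no metric of positive scalar curvature, for any $\ell\geq 0$.*

*Proof.* Realize this manifold as the blowup $X$ of $X_0$ at $\ell$ distinct points. Then $X$ is Kähler and $K_X=K_0+\sum E_i$, where $K_0$ is the pullback of $K_{X_0}$. By (B), $K_0^2\ge0$ and $K_0\cdot[\omega]\ge0$. Thus $K_0\in\overline{\mathcal P}$.

Suppose that $g$ has positive scalar curvature, and let $x=[\sigma]\in\mathcal P$ be given by Theorem 1.1. Let $I=\{i:x\cdot E_i<0\}$, let $\psi$ be the composite of the $\psi_i$ with $i\in I$, and put
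$$y=\psi^*x=x+2\sum_{i\in I}(x\cdot E_i)E_i.$$
Then $y\in H^{1,1}_{\mathbb R}$, $y^2=x^2>0$ and $x\cdot y\geq x^2>0$. Hence $y\in\mathcal P$. Since $y\cdot E_i=|x\cdot E_i|$ for all $i$,
$$K_X\cdot y=K_0\cdot y+\sum_i E_i\cdot y\ge0.$$
But $y$ is represented by the closed form $\psi^*\sigma$, which is self-dual for the metric $\psi^*g$ of positive scalar curvature. This contradicts Corollary 1.2. ∎

*Proof of Theorem 0.1 and Corollary 0.2.* Let $X$ be a complex surface diffeomorphic to a rational surface. Then $b_1(X)=0$, and $X$ has a metric of positive scalar curvature. If $X$ were of general type, its minimal model would be projective, and (A) and (B) would contradict Proposition 1.4. This proves the theorem.

For the corollary we use two more results from [1]: a surface with even $b_1$ is Kähler, and a surface with $b_1=0$ and $\kappa=-\infty$ is rational. By the first of these and Proposition 1.4, $\kappa(X)=-\infty$. By the second, $X$ is rational. ∎

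## 2. A finite-dimensional family of Dirac operators

From now on $X$ and $g$ are as in Theorem 1.1. Let $g_0$ be the Kähler metric, and put $g_t=(1-t)g_0+tg$ for $0\le t\le1$. Write $s_t$ and $dv_t$ for the scalar curvature and volume form of $g_t$. The symbols $(\cdot,\cdot)$, $\|\cdot\|$, $d^*$ and $\Delta$ denote the $L^2$ product, $L^2$ norm, codifferential and Hodge Laplacian of $g_0$. Hermitian products are linear in the first variable.

### 2.1. Generalities on spinors

The material of this subsection is standard; see [12, Appendix D] and [15, Chapter 3 and Section 5.1]. The linear elliptic theory used later can be found in [12, Chapter III].

Fix the bundles
$$S^+=\Lambda^{0,0}\oplus\Lambda^{0,2},\qquad S^-=\Lambda^{0,1},$$
with the Hermitian metrics given by $g_0$. Clifford multiplication by a real covector $v$ is
$$\rho_0(v)=\sqrt2\,\bigl(v^{0,1}\wedge{}-(v^{0,1}\wedge{})^*\bigr).$$
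Let $T_t$ be the positive $g_0$-symmetric automorphism of $T^*X$ with $|T_tv|_{g_0}=|v|_{g_t}$. Then $\rho_t=\rho_0\circ T_t$ is a Clifford multiplication for $g_t$ on the same bundles. It extends to $2$-forms by $\rho_t(v\wedge w)=\frac12[\rho_t(v),\rho_t(w)]$, and $g_t$-anti-self-dual forms act as zero on $S^+$.

For $\varphi\in S^+$, define a real $g_t$-self-dual form $\sigma_t(\varphi)$ by requiring
$$\eta\wedge\sigma_t(\varphi)=\langle i\rho_t(\eta)\varphi,\varphi\rangle\,dv_t\tag{1}$$
for all real $2$-forms $\eta$. The operator $i\rho_0(\omega)$ is $2$ on $\Lambda^{0,0}$ and $-2$ on $\Lambda^{0,2}$. Also $\rho_0(\gamma+\bar\gamma)\alpha=2\alpha\gamma$ for $\alpha\in\Lambda^{0,0}$ and $\gamma\in\Lambda^{0,2}$. So for $\varphi=(\alpha,\beta)$ we have
$$\sigma_0(\varphi)=(|\alpha|^2-|\beta|^2)\,\omega-2i\bar\alpha\beta+2i\alpha\bar\beta.\tag{2}$$
Since $T_t$ carries $\sigma_t(\varphi)$ to $\sigma_0(\varphi)$, it follows that
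$$|\sigma_t(\varphi)|_{g_t}=\sqrt2\,|\varphi|^2.\tag{3}$$

The Chern connection on $\det S^+=K_X^{-1}$ has curvature $2ik$, where $k$ is a closed real form with $[k]=\pi K_X$. Together with the Levi-Civita connection of $g_t$, it determines a unitary connection $\nabla_t$ on $S^\pm$ for which $\rho_t$ is parallel. For a real $1$-form $a$, set $\nabla_{t,a}=\nabla_t+ia$, and let
$$D_{t,a}:L^2_1(S^+)\to L^2(S^-)$$
be its Dirac operator. This operator is elliptic, hence Fredholm, and depends smoothly on $(t,a)$. We need three facts about it.

First, if $D_{t,a}\varphi=0$, then the Lichnerowicz formula
$$D_{t,a}^*D_{t,a}=\nabla_{t,a}^*\nabla_{t,a}+\tfrac14s_t+i\rho_t(k+da)$$
gives, with adjoints and norms taken for $g_t$,
$$\int|\nabla_{t,a}\varphi|^2dv_t+\int da\wedge\sigma_t(\varphi)=-\frac14\int s_t|\varphi|^2dv_t-\int k\wedge\sigma_t(\varphi).\tag{4}$$

Second, $\nabla_{t,a}$ is also unitary and makes $\rho_t$ parallel, so we may use it to differentiate (1). Writing $\nabla$ for the Levi-Civita connection of $g_t$, we obtain
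$$|\nabla\sigma_t(\varphi)|\le C_0\,|\varphi|\,|\nabla_{t,a}\varphi|,\tag{5}$$
where $C_0$ is a universal constant. In particular, it does not depend on $a$.

Third, since $g_0$ is Kähler,
$$D_{0,a}(\alpha,\beta)=\sqrt2\,(\bar\partial_a\alpha+\bar\partial_a^*\beta),\qquad\text{where }\ \bar\partial_a=\bar\partial+ia^{0,1}\wedge{}.\tag{6}$$
By Hodge theory, the cokernel of $D_{0,0}$ is $H^{0,1}(X)$, which is zero because $b_1(X)=0$. Its kernel consists of the pairs with $\alpha$ constant and $\bar\beta$ holomorphic, and so has complex dimension $1+p_g$.

### 2.2. The equations and the passage to the limit

For a positive integer $n$, let $V_n$ be the span of the real $1$-forms which are eigenforms of $\Delta$ with eigenvalue at most $n$. These spaces are finite-dimensional and increase with $n$. Their union is dense in the smooth real $1$-forms for the $C^\infty$ topology.

**Definition.** Let $0\le t\le1$ and $r\ge0$. For a nonzero section $\varphi$ of $S^+$, put
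$$\sigma=\frac{\sigma_t(\varphi)}{\int|\varphi|^2dv_t},\qquad h=\int\omega\wedge\sigma.$$
A pair $(a,\varphi)$, with $a\in V_n$ and $\varphi\ne0$, is a *solution of type $(n,t,r)$* if

&emsp;(i) $D_{t,a}\varphi=0$;

&emsp;(ii) $(a,b)=r\int db\wedge\sigma$ for every $b\in V_n$;

&emsp;(iii) $\int\theta\wedge\sigma=0$ for every holomorphic $2$-form $\theta$.

By (i) and linear elliptic regularity, $\varphi$ is smooth. Multiplying $\varphi$ by a nonzero complex number does not change $\sigma$, so we may assume that $\int|\varphi|^2dv_t=1$ when convenient. By (3),
$$\int|\sigma|_{g_t}\,dv_t=\sqrt2.\tag{7}$$

The following existence statement will be proved in Section 3.

**Proposition 2.1.** *For every sufficiently large $n$, there is a solution of type $(n,1,n)$ with $h>0$.*

Its proof and its application both rest on the next lemma.

**Lemma 2.2.** *Suppose that for infinitely many $n$ we are given a solution $(a_n,\varphi_n)$ of type $(n,t_n,n)$, with associated form $\sigma^{(n)}$. Then along a subsequence $t_n\to t$ and $\sigma^{(n)}\to\sigma$ in $L^1$, where $\sigma$ is a smooth closed $g_t$-self-dual form and $[\sigma]\in\mathcal P\cup-\mathcal P$. In particular, the values of $h$ have a nonzero limit along this subsequence.*

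*Proof.* Normalize $\varphi_n$. Taking $b=a_n$ in (ii) gives $\int da_n\wedge\sigma^{(n)}=\|a_n\|^2/n$. Hence (3) and (4) yield
$$\int|\nabla_{t_n,a_n}\varphi_n|^2dv_{t_n}+\frac{\|a_n\|^2}{n}
=-\frac1{4\sqrt2}\int s_{t_n}|\sigma^{(n)}|_{g_{t_n}}\,dv_{t_n}-\int k\wedge\sigma^{(n)}.\tag{8}$$
By (7), the right side is at most a constant $C$ independent of $n$.

By (5) and the Cauchy–Schwarz inequality, $\int|\nabla\sigma^{(n)}|\,dv_{t_n}\le C_0\sqrt C$. The metrics $g_t$ are uniformly equivalent to $g_0$, and their Levi-Civita connections differ from that of $g_0$ by uniformly bounded tensors. So the forms $\sigma^{(n)}$ are bounded in the space $L^1_1$ of integrable forms with integrable first derivatives. The inclusion $L^1_1\subset L^1$ is compact, by the Rellich–Kondrachov theorem. Thus along a subsequence $t_n\to t$ and $\sigma^{(n)}\to\sigma$ in $L^1$. The limit is $g_t$-self-dual and satisfies (iii) and (7). In particular, it is not zero.

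Fix $b\in V_m$. For $n\ge m$, condition (ii) and the bound $\|a_n\|^2\le Cn$ give
$$\Bigl|\int db\wedge\sigma^{(n)}\Bigr|=\frac{|(a_n,b)|}{n}\le\sqrt{\frac Cn}\,\|b\|.$$
Therefore $\int db\wedge\sigma=0$. By density this holds for every smooth $b$, so $d\sigma=0$ in the sense of distributions. Being self-dual, $\sigma$ is also coclosed for $g_t$. It is therefore harmonic, and hence smooth.

Finally, $[\sigma]^2=\int|\sigma|^2_{g_t}dv_t>0$, and $[\sigma]\in H^{1,1}_{\mathbb R}$ by (iii). Thus $[\sigma]\in\mathcal P\cup-\mathcal P$. ∎

*Proof that Proposition 2.1 implies Theorem 1.1.* Apply Lemma 2.2 to the solutions given by the proposition. Here $t_n=1$, so the limit $\sigma$ is closed and $g$-self-dual. Since $h>0$ for each solution, $[\sigma]\in\mathcal P$. The left side of (8) is nonnegative, and the right side is continuous for $L^1$ convergence. Hence
$$0\le-\frac1{4\sqrt2}\int s\,|\sigma|_g\,dv_g-\pi K_X\cdot[\sigma],$$
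which is the required inequality. ∎

## 3. Existence of solutions

We start from the solution $a=0$, $\varphi=(1,0)$ at $t=r=0$. We first increase $r$ from $0$ to $n$, and then increase $t$ from $0$ to $1$. The point is that $h$ cannot vanish along the way. For the second stage this follows from Lemma 2.2, and for the first stage from the next lemma.

### 3.1. The case of the Kähler metric

**Lemma 3.1.** *Let $(a,\varphi)$ be a solution of type $(n,0,r)$, and write $\varphi=(\alpha,\beta)$. Then $\alpha$ or $\beta$ vanishes identically. Accordingly, $h=-2$ or $h=2$.*

*Proof.* Normalize $\varphi$. On forms of any degree, let $\Pi$ be the orthogonal projection onto the sum of the eigenspaces of $\Delta$ with eigenvalue at most $n$. It commutes with $d^*$ and with the Hodge star. Since $g_0$ is Kähler, it also preserves types.

As $\sigma$ is self-dual, $\int db\wedge\sigma=(b,d^*\sigma)$. So (ii) says that $a=r\,d^*\Pi\sigma$. If $\xi$ is self-dual, then $d^*d\xi=*\,dd^*\xi$, and so the self-dual part of $dd^*\xi$ is $\frac12\Delta\xi$. Forms of type $(0,2)$ are self-dual. Taking $\xi=\Pi\sigma$, we get
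$$(da)^{0,2}=\frac r2\,\Delta\tau,\qquad\text{where }\ \tau=\Pi\sigma^{0,2}.$$

Now $\bar\partial_a^2\alpha=i\alpha\,(da)^{0,2}$, and $\sigma^{0,2}=-2i\bar\alpha\beta$ by (2). Pair the equation $\bar\partial_a\alpha+\bar\partial_a^*\beta=0$ with $\bar\partial_a^*\beta$. This gives
$$\begin{aligned}
0&=(\bar\partial_a^2\alpha,\beta)+\|\bar\partial_a^*\beta\|^2\\
&=\tfrac12\bigl((da)^{0,2},\sigma^{0,2}\bigr)+\|\bar\partial_a^*\beta\|^2\\
&=\tfrac r4\,(\Delta\tau,\tau)+\|\bar\partial_a^*\beta\|^2.
\end{aligned}$$
Both terms in the last line are nonnegative, so both vanish. Hence $(da)^{0,2}=0$, $\bar\partial_a^*\beta=0$ and $\bar\partial_a\alpha=0$.

Since $H^{0,1}(X)=0$, there is a complex function $f$ with $\bar\partial f=ia^{0,1}$. Then $\bar\partial_a=e^{-f}\,\bar\partial\,e^{f}$ and $\bar\partial_a^*=e^{\bar f}\,\bar\partial^*e^{-\bar f}$. It follows that $\alpha=c\,e^{-f}$ and $\beta=e^{\bar f}\,\bar\theta$, where $c$ is a constant and $\theta$ is a holomorphic $2$-form. Thus $\sigma^{0,2}=-2i\,\bar c\,\bar\theta$.

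Condition (iii), applied to this $\theta$, gives $\bar c\int\theta\wedge\bar\theta=0$. So $c=0$ or $\theta=0$. The value of $h$ follows from (2). ∎

### 3.2. Counting solutions modulo 2

We use the homotopy invariance of the mod $2$ degree in the following form.

**Lemma 3.2.** *Let $Y$ be a finite-dimensional manifold with boundary, and let $\Phi$ be a smooth section of a real vector bundle of rank $\dim Y-1$ over $Y$. Let $Z$ be a compact, relatively open subset of $\Phi^{-1}(0)$. Suppose that $\Phi|_{\partial Y}$ is transverse to zero at a point $z\in Z\cap\partial Y$. Then $Z\cap\partial Y$ contains a point other than $z$.*

*Proof.* Suppose not. Choose an open set $U\supset Z$ such that $\overline U$ is compact and $\overline U\cap\Phi^{-1}(0)=Z$. Choose sections $e_1,\dots,e_q$ which span the fibers over $\overline U$. By Sard's theorem, for almost every $\varepsilon\in\mathbb R^q$, both $\Phi+\sum\varepsilon_je_j$ and its restriction to $\partial Y$ are transverse to zero in $U$.

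If $\varepsilon$ is small, this section has no zero on $\overline U\setminus U$. By the inverse function theorem, it also has exactly one zero on $U\cap\partial Y$. Its zero set in $U$ is then a compact $1$-manifold with exactly one boundary point, which is impossible. ∎

*Proof of Proposition 2.1.* By Lemma 2.2, for all large $n$ no solution of type $(n,t,n)$ with $0\le t\le1$ has $h=0$. Fix such an $n$. Choose a smooth map $u\mapsto(t(u),r(u))$, $0\le u\le1$, which runs from $(0,0)$ to $(1,n)$ inside
$$\bigl(\{0\}\times[0,n]\bigr)\cup\bigl([0,1]\times\{n\}\bigr),$$
pausing at the corner. By Lemma 3.1 and the choice of $n$, every solution along this path has $h\ne0$. By (ii) and (7), the forms $a$ which occur in these solutions are bounded in the finite-dimensional space $V_n$. So they lie in a compact subset of some open ball $B\subset V_n$ centered at $0$.

We now describe the solutions as the zeros of a section over a finite-dimensional manifold. The operators $D_{t,a}$ are Fredholm, surjectivity is an open condition, and $[0,1]\times\overline B$ is compact. Hence there is a complex subspace $W\subset L^2(S^-)$, of finite dimension $m$, such that $D_{t,a}$ maps onto $L^2(S^-)/W$ for all $(t,a)\in[0,1]\times\overline B$. The kernels
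$$N_{u,a}=D_{t(u),a}^{-1}(W)$$
of these surjections form a smooth complex vector bundle $N$ over $[0,1]\times B$. Since $D_{0,0}$ is onto and has kernel of dimension $1+p_g$, the rank of $N$ is $m+1+p_g$.

Let $Y$ be the bundle of complex lines in $N$, and let $L\to Y$ be the tautological line bundle. The boundary of $Y$ lies over $u=0$ and $u=1$, and
$$\dim_{\mathbb R}Y=1+\dim V_n+2m+2p_g.$$
Define a smooth section $\Phi$ of $\operatorname{Hom}_{\mathbb C}(L,W)\oplus V_n^*\oplus H^0(K_X)^*$ by
$$\Phi(u,a,\mathbb C\varphi)=\Bigl(D_{t(u),a}\big|_{\mathbb C\varphi},\quad b\mapsto(a,b)-r(u)\int db\wedge\sigma,\quad\theta\mapsto\int\theta\wedge\sigma\Bigr).$$
This bundle has real rank $2m+\dim V_n+2p_g=\dim Y-1$. The zeros of $\Phi$ are exactly the solutions along the path, with $\varphi$ taken up to scale. They form a compact set, by the choice of $B$. The continuous function $h$ never vanishes on this set. So the subset $Z$ on which $h>0$ is compact and relatively open.

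Consider a point of $Z$ over $u=0$. Here $r=0$, so $a=0$ by (ii). Lemma 3.1 gives $\beta=0$, and then $\alpha$ is constant by (6). Conversely, $a=0$, $\varphi=(1,0)$ is a solution with $h=2$. Thus $Z$ has exactly one point $z$ over $u=0$.

We claim that $\Phi|_{\partial Y}$ is transverse to zero at $z$. Since the dimensions agree, it is enough to show that its derivative is injective. Take a tangent vector in the kernel.

- The second component of $\Phi$ over $u=0$ is the isomorphism $a\mapsto(a,\cdot)$. So the vector is tangent to the fiber $\mathbb P(N_{0,0})$, and is represented by some $\dot\varphi\in N_{0,0}$ modulo $\mathbb C\cdot(1,0)$.
- The first component gives $D_{0,0}\dot\varphi=0$. So we may take $\dot\varphi=(0,\bar\theta)$ with $\theta$ holomorphic.
- By (2), the third component, evaluated on $\theta$, gives $\int\theta\wedge\bar\theta=0$. So $\dot\varphi=0$.

This proves the claim. By Lemma 3.2, $Z\cap\partial Y$ has a second point, which must lie over $u=1$. It is a solution of type $(n,1,n)$ with $h>0$. This proves Proposition 2.1, and with it Theorems 1.1 and 0.1. ∎

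## References

1. W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact Complex Surfaces*, second edition, Springer, Berlin, 2004.
2. S. Bauer, M. Furuta, *A stable cohomotopy refinement of Seiberg–Witten invariants: I*, Invent. Math. **155** (2004), 1–19.
3. R. Brussee, *The canonical class and the $C^\infty$ properties of Kähler surfaces*, New York J. Math. **2** (1996), 103–146.
4. S. K. Donaldson, *Irrationality and the $h$-cobordism conjecture*, J. Differential Geom. **26** (1987), 141–168.
5. R. Friedman, J. W. Morgan, *On the diffeomorphism types of certain algebraic surfaces I*, J. Differential Geom. **27** (1988), 297–369.
6. R. Friedman, J. W. Morgan, *Algebraic surfaces and Seiberg–Witten invariants*, J. Algebraic Geom. **6** (1997), 445–479; arXiv:alg-geom/9502026.
7. R. Friedman, Z. Qin, *On complex surfaces diffeomorphic to rational surfaces*, Invent. Math. **120** (1995), 81–117.
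8. M. Furuta, *Monopole equation and the $\frac{11}{8}$-conjecture*, Math. Res. Lett. **8** (2001), 279–291.
9. M. Furuta, S. Matsuo, *The perturbation of the Seiberg–Witten equations revisited*, arXiv:1405.1219.
10. M. Gromov, H. B. Lawson, *The classification of simply connected manifolds of positive scalar curvature*, Ann. of Math. **111** (1980), 423–434.
11. P. Kronheimer, T. Mrowka, *Monopoles and Three-Manifolds*, Cambridge University Press, 2007.
12. H. B. Lawson, M.-L. Michelsohn, *Spin Geometry*, Princeton University Press, 1989.
13. C. LeBrun, *On the scalar curvature of complex surfaces*, Geom. Funct. Anal. **5** (1995), 619–628.
14. C. LeBrun, *Yamabe constants and the perturbed Seiberg–Witten equations*, Comm. Anal. Geom. **5** (1997), 535–553; arXiv:dg-ga/9605009.
15. J. W. Morgan, *The Seiberg–Witten Equations and Applications to the Topology of Smooth Four-Manifolds*, Mathematical Notes **44**, Princeton University Press, 1996.
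16. C. Okonek, A. Teleman, *Seiberg–Witten invariants and rationality of complex surfaces*, Math. Z. **225** (1997), 139–149; arXiv:alg-geom/9505014.
17. V. Y. Pidstrigach, A. N. Tyurin, *Invariants of the smooth structure of an algebraic surface arising from the Dirac operator*, Russian Acad. Sci. Izv. Math. **40** (1993), 267–351.
18. C. H. Taubes, *The Seiberg–Witten invariants and symplectic forms*, Math. Res. Lett. **1** (1994), 809–822.
19. E. Witten, *Monopoles and four-manifolds*, Math. Res. Lett. **1** (1994), 769–796.
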